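# Monotone versus a priori complexity: the gap is neither log n nor log log n

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many bits are lost by predicting from the shortest encoding of a string instead of from all its encodings? For binary strings of length at most $n$, the largest loss $Km-KM$ was known to lie between roughly $\log\log n$ and $\log n$. We show that neither bound is the truth: the loss is at least $(\log n)^{1/13}$ and at most $O(\sqrt{\log n\,\log\log n})$. Measured against the complexity instead of the length, we determine it asymptotically: it reaches $(1+o(1))\log KM$.

## 1. Introduction

Logarithms are binary. A *predictor* is a function $p:\{0,1\}^*\to[0,1]$ with $p(x)\ge p(x0)+p(x1)$. Let $\mathbf M$ be the optimal lower semicomputable predictor, and put $KM=-\log\mathbf M$.

A *monotone machine* is an enumerable set of pairs (program, output) in which comparable programs have comparable outputs. For an optimal machine, $Km(x)$ is the length of a shortest program whose output extends $x$. Put
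$$\operatorname{gap}(n)=\max_{|x|\le n}\bigl(Km(x)-KM(x)\bigr).$$

Schubert [7] ends by asking whether the leading digit of every lower semicomputable predictor can be accounted for by shortest reduced encodings. This would give $\operatorname{gap}(n)=O(1)$, as Levin [5] had conjectured. To my knowledge, the best previous results are the following (see also [8, Chapter 5]).

- Gács [4] proved that the gap is unbounded.
- Day [2] proved that, for every $c<1$, infinitely many $x$ satisfy $Km(x)-KM(x)>c\log\log|x|$.
- The classical upper bounds are $\log|x|+O(\log\log|x|)$ and $\log KM(x)+O(\log\log KM(x))$.

We prove three new results.

**Theorem 1.** $\operatorname{gap}(n)=O(\sqrt{\log n\,\log\log n})$.

**Theorem 2.** $\operatorname{gap}(n)\ge(\log n)^{1/13}$ for all large $n$.

**Theorem 3.** For infinitely many $x$,
$$Km(x)-KM(x)\ge\log KM(x)-O(\log\log KM(x)).$$

Theorem 3 matches the classical upper bound in terms of $KM$. Theorems 1 and 2 leave the exact exponent of $\log n$ open. I have not optimized $1/13$.

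The reduction to an allocation game is due to Gács. The adversary in Theorem 3 uses the binary search familiar from mistake bounds for thresholds [6]. Our use of dyadic time intervals is inspired by [1] and [3].

Trees have the root on top. The words *under* and *above* include equality. An *aligned* interval of length $s$ has the form $[is,(i+1)s)$ with $i$ an integer. Parameters are local to each section.

## 2. The request game and Theorem 3

Alice makes requests $(x,s)$, where $x$ is a binary string and the size $s$ is a power of two. The *mass* of a set of requests is the largest total size of a subset made at pairwise incomparable nodes. She must keep the mass at most 1.

Bob answers each request with an aligned interval of length $s$ in $[0,2^c)$. Incomparable nodes must receive disjoint intervals. Alice wins if he cannot answer.

**Lemma 4.** Let $n_c,k_c$ be computable. Suppose that for all large $c$ Alice wins using strings of length at most $n_c$ and sizes at least $2^{-k_c}$. Then for all large $c$ some $x$ satisfies
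$$|x|\le n_c,\qquad KM(x)\le k_c+O(\log c),\qquad Km(x)-KM(x)\ge c-O(\log c).$$

*Proof.* The game is finite, so a winning strategy can be computed. Let Bob answer $(x,2^{-i})$ when he finds a program of length at most $i+c$ for $x$. He pads it to length $i+c$ and scales its dyadic interval by $2^c$. These answers are legal, so some request $(x,2^{-i})$ is never answered. Then $Km(x)>i+c$.

The mass $p_c(y)$ of the requests under $y$ is a lower semicomputable predictor, uniformly in $c$. Summing $p_c/(c(c+1))$ gives $KM(x)\le i+O(\log c)$. ∎

*Proof of Theorem 3.* Put $C=2^c$, $D=2C$, $R=4C^2$ and $s_j=R^{j-D}/2$. We define recursive calls. A level-0 call at $v$ requests $(v,s_0)$.

A level-$j$ call at $v$ maintains an interval $[l,r]$ of nonnegative integers, initially with $2^{R+C/s_0}-1$ elements. It repeatedly takes the midpoint $i$ and makes a level-$(j-1)$ call at $v0^i1$.

- The subcall is *outer* if one of its answers meets an aligned interval of length $s_j$ that no earlier answer met. Then set $l=i+1$.
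- Otherwise the subcall is *inner*. Then set $r=i-1$.

After $R$ inner subcalls, it requests $(v0^l,s_j)$. This node is above all the inner subcalls and incomparable with all the outer ones. Alice makes one level-$D$ call at the root.

All answers are pairwise disjoint. Indeed, suppose the answer $I$ to a call's final request meets an earlier answer, and take the first such answer. By definition it was not given in an inner subcall of this call. So it belongs to an incomparable node, which is illegal.

Let $a_j$ be $s_j$ times the number of level-$j$ calls started. Together these calls have at most $C/s_j$ outer subcalls, so $a_{j-1}\le a_j+C/R$. Hence $a_0\le1$. A request of size $s_j$ has at least $R^j$ level-0 requests under it, so the mass is at most 1.

If Bob answered everything, each $a_j$ would be at least $1/2$. His disjoint answers would then have total length at least $(D+1)/2>C$. So Alice wins with $k_c=O(c2^c)$, and Lemma 4 applies. ∎

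## 3. The lower bound

### 3.1 Reduction to a packing game

Let $C=2^\lambda$, let $D$ and $M$ be powers of two, and put $S=M^D$. The *sand game* uses the complete $M$-ary tree with leaves at level 0 and root at level $D$. Alice calls leaves one at a time, each at most once. Bob answers with a finite union of intervals of total length at most 1, disjoint from his earlier answers. This set is the *sand* of the leaf.

For $1\le j\le D$, a *$j$-block* is an aligned interval of length $M^j/C$. Its *vacancy* is the fraction not covered by sand. It is *pure* if it contains sand and all this sand comes from under one level-$j$ node, called its node. A *winner* is a block that, at the end of the game, is pure and has vacancy at most $\varepsilon$.

**Proposition 5.** For large $\lambda$ there are computable $D,M,\varepsilon$ with
$$D,\ \log M,\ 1/\varepsilon\le 2^{\lambda^{12}(\log\lambda)^{O(1)}}$$
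such that Alice can call at least $3S/4$ leaves and ensure that, at some level, the winners have total length less than $S/(4C)$.

*Proof of Theorem 2 from Proposition 5.* Put $\lambda=c+3$. Consider the request game without bounds on mass or space. Say that a strategy has *ratio* $\alpha$ if, for some power of two $\mu_0$, it always ends with mass $\mu\in[\mu_0/2,\mu_0]$ and with answers whose union has length at least $\alpha\mu$. We can choose $\mu_0$ by rescaling. A single request has ratio 1, and any ratio above $2^{c+1}=C/4$ wins the original game.

Suppose we have ratio $\alpha\le C/4$, and take $\mu_0=4/C$. Play the sand game, embedding its tree in the binary tree. Calling a leaf means running our strategy under it. Its sand is a subset of the resulting answers of length exactly $\alpha\mu\le1$.

Let $j$ be the level given by Proposition 5. At least half of its nodes have had at least half their leaves called, and fewer than a quarter have a winner. Request size $M^j/C$ at every node with the first property but not the second.

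These requests do not increase the mass. Their answers are disjoint and have vacancy greater than $\varepsilon$. So they add length at least $\varepsilon S/(4C)$ to sand of total length at most $S$.

Repeat this in incomparable subtrees until the mass exceeds $S\mu_0$. Three runs suffice, and the final mass is at most $2S\mu_0$. We obtain ratio $\alpha(1+\varepsilon/(4C))$, using additional depth $D\log M+2$.

After $O(C\lambda/\varepsilon)$ iterations Alice wins, with $\log n_c\le c^{12}(\log c)^{O(1)}$. Apply Lemma 4 with $c=\lceil2(\log n)^{1/13}\rceil$. ∎

We now prove Proposition 5. Alice repeatedly postpones a random part of the tree. If Bob fills a large block before that part arrives, he ruins some of the small blocks inside it. Her schedule forces this to happen too often.

### 3.2 Alice's schedule

A *schedule* on a level interval $J=[p,q]$ is executed on a level-$q$ node $v$ and a set $X$ of level-$(p-1)$ nodes under $v$. Every level-$p$ node under $v$ has equally many children in $X$. The schedule calls some elements of $X$. There are four constructions.

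- **All** calls every element of $X$.
- **None** calls no element.
- **Split**$_\theta(P,P')$ chooses a *tail* containing a fraction $\theta$ of each parent's children in $X$. It executes $P$ on the other elements, which is its *first part*. Then it executes $P'$ on the tail.
- **Stack**$(P_1,\dots,P_b)$ divides $J$ into $b$ equal *segments*, highest first, and executes $P_1$ at $v$. Whenever $P_i$ with $i<b$ calls a node, $P_{i+1}$ is immediately executed at that node. Each $P_i$ with $i<b$ uses all descendants at the appropriate level. The schedule $P_b$ uses those in $X$, and its calls are the calls of the stack.

The time span of an execution includes everything triggered by its calls. Set
$$r=\lambda+2,\quad \Pi=2000\lambda,\quad A=2^{\lceil7000\lambda\log\lambda\rceil},\quad m=(r+\Pi)\log(8A)+2,$$
$$Z=6(m+1)\Pi,\quad s=\lceil\Pi\log Z\rceil+1,\quad w=3m+\log(2A),$$
$$D=(2A)^r2^{(\Pi Z+1)w},\quad M=2^{12AD},$$
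$$\kappa_1=m+4,\quad\kappa_2=s(2+(m+1)\kappa_1),\quad\kappa_3=r(2r+\kappa_2),$$
$$\eta=1/(AD),\quad\varepsilon=\eta^{\kappa_3}.$$
Both $\log D$ and $\kappa_3$ are at most $\lambda^6(\log\lambda)^{O(1)}$, which gives the required size bounds.

An *address* is a word over $\{0,\dots,m\}$ of length at most $\Pi$. It is *inner* if its length is less than $\Pi$. Give each inner address a colour $\chi(\alpha)\in\{1,\dots,Z\}$ so that every prefix-closed set of $s$ inner addresses has at least $\Pi$ colours. This is possible because a random colouring fails with probability at most
$$(e(m+1))^sZ^\Pi(\Pi/Z)^s<1.$$
Put $k(\alpha)=((\Pi-|\alpha|-1)Z+\chi(\alpha))w$. Different lengths or different colours give different values of $k$.

Alice executes $\mathrm{Main}_0$ on $[1,D]$, with $X$ the set of all leaves. The schedules are defined as follows.

- For $i<r$, $\mathrm{Main}_i$ is a stack of $2A$ copies of $\mathrm{Split}_{1/2}(\mathrm{Main}_{i+1},\mathrm{Main}_{i+1})$. Also $\mathrm{Main}_r=\mathrm{Pass}_\emptyset$.
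- $\mathrm{Pass}_\alpha$ is All if $|\alpha|=\Pi$. Otherwise it is a stack of $b=|J|/2^{k(\alpha)}$ copies of $\mathrm{Split}_{A/b}(\mathrm{All},\mathrm{Spine}_\alpha(0,0))$.
- $\mathrm{Spine}_\alpha(u,d)$ is None if $u=m$, and is $\mathrm{Pass}_{\alpha0}$ if $d>2u$. Otherwise it is
$$\mathrm{Stack}\Bigl(\mathrm{Split}_{1/16}\bigl(\mathrm{Pass}_{\alpha(u+1)},\mathrm{Spine}_\alpha(u+1,d)\bigr),\ \mathrm{Spine}_\alpha(u,d+1)\Bigr).$$
We call the last two spines its upper and lower child.

A spine halves its interval fewer than $3m$ times, so always $b\ge2A$. We call the stacks in the first two items *guards*. Each guard consists of $b\ge2A$ splits with $\theta=A/b$.

An *occurrence* is a node of the expression tree of $\mathrm{Main}_0$. It is executed at most once at each node $v$. Each level belongs to the intervals of at most
$$N_0=O(2^rm(m+1)^\Pi)\le A/C^4$$
occurrences. Since $D^{N_0}$ divides $M$, all tail sizes are integers.

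**Alice calls enough leaves.** Let the *share* of an occurrence be the product of the fractions, $\theta$ or $1-\theta$, given to it by the enclosing splits. Under each node of its level interval, exactly this fraction of the leaves is routed to it.

The occurrences of $\mathrm{Pass}_\emptyset$ have total share $(2A)^r$. A pass of share $\mu$ starts spines of total share $A\mu$. Within one spine, at most $2^{3u+2}$ occurrences have first argument $u$, and each has relative share $16^{-u}$. So its child passes have total relative share at most 8, and its occurrences of None have at most $4\cdot2^{-m}$.

Every uncalled leaf is routed to some None. The uncalled fraction is therefore at most $(8A)^{r+\Pi}2^{-m}=1/4$.

### 3.3 Choosing the tails

A block is *born* once its vacancy is at most $3/4$. Let $\Omega$ be the union of all blocks ever born, so $|\Omega|\le4S$. The current *rank* of a block is the largest integer $\kappa\le\kappa_3$ such that its vacancy is at most $\eta^\kappa$.

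Call a point *good* if, at all times and for all $i<j$, its $i$-block has rank at least the rank of its $j$-block minus 1. When a block first reaches rank $\kappa\ge2$, its subblocks of vacancy greater than $\eta^{\kappa-1}$ cover at most a fraction $\eta$ of it. Ranks never decrease. Hence the points that are not good have measure at most
$$4SD\kappa_3\eta\le S/C^3.\tag{1}$$

Consider an execution $\sigma$ of a split on $J=[p,q]$, with fraction $\theta_\sigma$. A block $B$ of level less than $p$ is *exposed* in $\sigma$ if, when $\sigma$ starts, it is born and pure and its node is under an element of $X$.

Suppose $B$ is exposed and has rank $\kappa$ when $\sigma$ starts. We say that $\sigma$ *threatens* $B$ if, at some moment of the first part, a pure block that contains $B$ and has level in $J$ has rank at least $\kappa+2$. Define
$$\operatorname{risk}(B)=\sum_{\sigma\text{ threatens }B}\theta_\sigma .$$

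**Lemma 6.** Alice can choose the tails so that, at each level, the winners containing a good point satisfy $\sum_B|B|e^{\operatorname{risk}(B)}\le5S$.

*Proof.* When $\sigma$ starts, give each exposed block a *record*. It consists of the current rank and, for every split occurrence in which the block was previously exposed:

- its rank at the start of that execution;
- whether its node was under the tail;
- whether the first part has finished and, if so, whether it was threatened.

There are at most $2^{AD}$ records. A *class* consists of the exposed blocks with the same level, the same record and the same containing $p$-block $B^\circ$.

Alice chooses the tail so that, in each class, the total length of the blocks whose nodes are under the tail is at least $\theta_\sigma$ times the length of the class, minus $M^{-1/3}|B^\circ|$.

To see that she can, divide each parent's children in $X$ into packets of size $1/\theta_\sigma$ and choose one child independently from each packet. One child accounts for class length at most $4M^{p-1}=4C|B^\circ|/M$. By Hoeffding's inequality, a class fails with probability at most $\exp(-M^{1/3}/(2C))$. There are at most $4CDS$ nonempty classes, so some choice works for all of them.

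Put $f_\sigma(B)=0$ if the node of $B$ is under the tail, and $f_\sigma(B)=1/(1-\theta_\sigma)$ otherwise. Ordering executions by starting time gives
$$\prod_{\sigma\text{ threatens }B}f_\sigma(B)=1+\sum_\sigma c_\sigma(B)(f_\sigma(B)-1).\tag{2}$$
Here $c_\sigma(B)=0$ unless $\sigma$ threatens $B$. If it does, $c_\sigma(B)$ is the product of $f_{\sigma'}(B)$ over the earlier-starting $\sigma'$ that threaten $B$. Thus $0\le c_\sigma\le2^{AD}$.

We claim that $c_\sigma$ is constant on each class. Whether $\sigma$ threatens $B$ depends only on the class. Suppose it does, and let $\sigma'$ be an earlier-starting execution in which $B$ is exposed. There are three cases.

- The first part of $\sigma'$ finished before $\sigma$ began. Then the record tells whether it threatened $B$.
- The execution $\sigma$ is a subschedule of that first part. Then $\sigma'$ also threatens $B$, because its level interval contains $J$ and ranks never decrease.
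- The execution $\sigma$ runs inside a call made by that first part. Then the levels of $\sigma'$ lie above $J$, so its threat depends only on $B^\circ$ and the recorded rank.

This proves the claim.

If $c_\sigma\ne0$ on a class, then $B^\circ\subseteq\Omega$, and at some moment $B^\circ$ contains sand only from under the node at which $\sigma$ is executed. For a given occurrence and a given $B^\circ$, this happens in at most one execution.

Multiply (2) by $|B|$ and sum over the blocks of one level that are ever born. The result is at most
$$4S+N_0D\cdot2^{2AD}\cdot2M^{-1/3}\cdot4S\le5S.$$

Finally, a winner whose node is under the tail receives no sand during the first part. If it is also threatened, it contains no good point. So for winners containing a good point, the left side of (2) is at least $e^{\operatorname{risk}(B)}$. ∎

### 3.4 Winners cannot be plentiful at every level

Suppose that the winners have total length at least $S/(4C)$ at every level.

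For a good point $\omega$, let $\mathcal W$ be the set of levels at which its block is a winner of risk at most $4\lambda$. We identify these levels with their blocks. Their nodes lie on one path, and "the execution" of an occurrence means its execution on that path.

The *progress* of $j\in\mathcal W$ in an occurrence containing level $j$ is the increase of its rank during the execution, or zero if there is none. A winner changes only when a leaf under its node is called. Thus its progress in a stack is its progress in its own segment, and its progress in a split is the sum over the two parts.

**Step 1: most levels make little progress in the first parts of guards.** Consider an executed guard on $J$. For $j\in\mathcal W\cap J$, let $a(j)$ be the largest rank, at the start of the guard, of a level at least $j$ in $\mathcal W\cap J$. Define $a'(j)$ in the same way at the end. Both functions are nonincreasing. By goodness, each exceeds the corresponding rank of $j$ by at most 1.

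A segment is *flat* if both functions are constant on it. At most $2\kappa_3$ segments are not flat. A flat segment with starting value $a$ *escapes* if one of its levels in $\mathcal W$ has rank at least $a+2$ at the end of the first part of its split.

An escaping split threatens every $j\in\mathcal W$ in a lower segment that has $a(j)=a$ and was born when the guard started. Indeed, the block of $j$ receives no sand between the start of the guard and the start of this split. Each such threat adds $A/b$ to the risk. So at most $4\lambda b/A$ escaping segments with value $a$ lie above the segment of $j$.

Call $j\in\mathcal W$ *exceptional* if, for some guard, either its segment is not flat, or it was born when the guard started and its segment escapes. One guard contributes at most
$$\bigl(2\kappa_3+(\kappa_3+1)(4\lambda b/A+1)\bigr)|J|/b=O(\kappa_3\lambda|J|/A)$$
exceptional levels. So there are at most $D/C^3$ in all.

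By (1), Lemma 6 and $|\Omega|\le4S$, the pairs $(\omega,j)$ with $j\in\mathcal W$ nonexceptional have measure at least $DS/(8C)$. A nonexceptional level that is born when a guard starts makes progress at most 2 in the first part of its split.

**Step 2: one pass carries much progress for many levels.** A nonexceptional block is born during some $\mathrm{Pass}_\emptyset$. That pass has share $2^{-r}$, so it fills at most a quarter of the block. The rank is still zero when the pass ends.

All later progress occurs in at most $r$ schedules $\mathrm{Main}_i$, namely the remaining second parts of enclosing splits. By Step 1, all but $2r$ of the progress in each is made in its last $\mathrm{Pass}_\emptyset$. The total progress is $\kappa_3$. Hence the block makes progress at least $\kappa_2$ in some $\mathrm{Pass}_\emptyset$ that starts after its birth.

Each level belongs to $2^r=4C$ occurrences of $\mathrm{Pass}_\emptyset$. By averaging, we can fix $\omega$, one such occurrence $P$ on an interval $J$, and a set $V\subseteq J$ of nonexceptional levels with these properties:

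- $|V|\ge|J|/(128C^2)$;
- every $j\in V$ is born when $P$ starts;
- every $j\in V$ makes progress at least $\kappa_2$ in $P$.

We will show that the average risk on $V$ exceeds $4\lambda$.

**Step 3: many segments are nearly uniformly occupied.** Call a pass inside $P$ *heavy for $j$* if $j$ makes progress at least $\kappa_1$ in it. At most one pass with a given address contains $j$, and the heavy addresses form a prefix-closed set.

For each $j\in V$, the heavy inner addresses have at least $\Pi$ different values of $k$. This is clear if some heavy address has length $\Pi$. Otherwise the progress in $P$ is at most $2+(m+1)\kappa_1$ times the number of heavy addresses. There are then at least $s$ of them, and the colouring applies.

Choose $j$ uniformly in $V$ and write its position in $J$ in binary. Its entropy is at least $\log|J|-3\lambda$. Consider a dyadic subinterval $I$ of $J$ of length $2^k$, where $k$ is a positive multiple of $w$. Call $I$ *regular* if, given $j\in I$, the next $3m$ bits have entropy at least $3m-1/100$.

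These groups of bits are disjoint for different $k$. By the chain rule, $j$ lies on average in at most $300\lambda$ irregular intervals.

Call a segment of an inner pass *useful* if it is regular and the pass is heavy for some level of $V$ in it. Counting segments of different passes separately, we have
$$\sum_{I\text{ useful}}|V\cap I|\ge(\Pi-300\lambda)|V|=1700\lambda|V|.\tag{3}$$

**Step 4: each useful segment creates risk.** Let $I$ be useful. It is flat, with some starting value $a$, and it does not escape. All levels of $V\cap I$ therefore have rank at most $a+1$ when its spine starts. By flatness and heaviness, they all have rank at least $a+\kappa_1-2>a+1+m$ when it ends.

Call an occurrence $Q=\mathrm{Spine}_\alpha(u,d)$ in this spine *calm* if all its levels in $V$ have rank at most $a+1+u$ after their progress in the $u$ preceding passes of the spine. The initial occurrence is calm, and so is the lower child of any calm occurrence. If a calm occurrence meets $V$, its levels must still make progress in it. So it is executed and is not None.

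Call $Q$ *critical* if it is calm but its upper child is not. Then some winner in its upper half reaches rank $a+u+3$ during the first part of its split. This split threatens every level of $V$ in the lower half, adding $1/16$ to its risk. Every level of $V$ whose branch through the spine ends in None lies in the upper half of a critical occurrence.

For a uniformly random level in $I$, the quantity $(2/3)^{2u-d}$ is a supermartingale along its branch. So the branch reaches $d>2u$ with probability at most $2/3$, and ends in None with probability at least $1/3$.

Let $\pi$ be uniform on $V\cap I$. By regularity and Pinsker's inequality, the $\pi$-probability of ending in None is at least $1/3-0.1$. A bit of bias less than $1/4$ has entropy less than $0.82$. So, by the chain rule, the occurrences with $\pi(\text{lower half})<\pi(\text{upper half})/3$ have total $\pi$-weight at most $0.06$. Therefore
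$$\sum_{Q\text{ critical}}\pi(\text{lower half of }Q)\ge\tfrac13\left(\tfrac13-0.16\right)>\tfrac1{20}.$$

Thus this spine contributes total risk at least $|V\cap I|/320$ to $V$. Different spines use different splits. By (3), the average risk on $V$ is at least $1700\lambda/320>4\lambda$, contradicting $V\subseteq\mathcal W$. This proves Proposition 5 and Theorem 2. ∎

## 4. The upper bound

### 4.1 Reduction to moving tokens

Let $n$ be a large power of two and $N=n^{10}$. Let $N\le S\le2^{2n}$ and $\Lambda=\lfloor\log_NS\rfloor\le n$. *Levels* are now the integers $1,\dots,\Lambda$, and they index sizes.

There are $S$ tokens. In a *move*, a new token enters the root, or a token moves to a child in the binary tree of depth $n$. Let $\#y$ be the number of tokens that have entered $y$. The pair $(y,j)$ becomes *due* when $\#y$ reaches $N^j$.

**Proposition 7.** For some $F=2^{O(\sqrt{\log n\log\log n})}$, Bob can computably *serve* every pair $(y,j)$ by the time it is due, giving $y$ an interval in $[0,FS)$ of length at least $N^j/F$. Incomparable nodes receive disjoint intervals. Alignment is not required.

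*Proof of Theorem 1 from Proposition 7.* Approximate $\mathbf M$ from below by a computable increasing sequence of rational predictors $\mathbf M_t$ [7, Lemma 1]. For each integer $0\le\rho<\log N$, play with $S=2^{2n-\rho}$, moving tokens so that $\#y=\lfloor S\mathbf M_t(y)\rfloor$.

Rescale Bob's space to $[0,1)$. Declare a string to be a program for $y$ when its dyadic interval lies inside an interval given to $y$. This defines a monotone machine, described by $O(\log\log n)$ bits.

For $|x|\le n$, choose $i$ with $2^{-i}<\mathbf M(x)\le2^{1-i}$. Then $i\le n+O(1)$, so for some $\rho$ we have $S2^{-i}=N^j$ with $j\ge1$. Hence $x$ gets a program of length at most $i+2\log F+2$. ∎

Bob must nest the intervals of different levels with almost no waste. We use two lemmas. The first handles tokens that are needed at a large size before they are needed at smaller sizes. The second arranges small intervals in runs that also serve as large intervals.

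### 4.2 Allocating in decreasing order

**Lemma 8.** Let $s_j=\theta N^j$ with $\theta>0$. Suppose demands $(y,j)$ arrive one at a time, each with at least $s_j$ *witnesses*, which are tokens currently under $y$. Suppose the levels witnessed by any one token never increase. Then Bob can answer each demand immediately with an interval of length $s_j$, in total space $7S$, keeping incomparable nodes disjoint.

*Proof.* If an earlier demand under $y$ had level at least $j$, reuse its answer and ignore the new demand.

Otherwise $y$ becomes the owner of a level-$j$ block of length $s_j$. A block is *clean* if nothing has been cut from it. A level-$j$ block is *full* if its free length is less than $s_{j-1}$. Use the first applicable rule.

1. Transfer to $y$ a clean level-$j$ block owned above $y$.
2. Cut a block from a nonfull block of greater level owned above $y$. Prefer the least level, and then the highest owner. Cuts are made from left to right.
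3. Use fresh space.

Intersecting answers belong to nodes above a common owner, so they are legal. Blocks of a given level are acquired in top-down order along every path. By rules 1 and 2, a path has at most two nonfull blocks of each level: one clean and one already cut.

The space used equals the sum of the free lengths of all blocks. Full blocks contribute at most $(n+1)\Lambda S/N\le S$.

Let $Z_j(v,t)$ be the free length, at time $t$, of the nonfull blocks of level at most $j$ owned under $v$. Let $w_j(v,t)$ count the tokens that have witnessed a demand of level at most $j$ under $v$. We prove $Z_j\le6w_j$ by induction on $j$, starting from $Z_0=0$.

Let $x$ be a highest node under $v$ that owns a nonfull level-$j$ block, and suppose it acquired the block at time $t_x$. After $t_x$, every increase of $Z_{j-1}(x,\cdot)$ comes from that block or from blocks of level at most $j$ owned by proper ancestors of $x$. These ancestors acquire no further such blocks. Thus
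$$Z_{j-1}(x,t)\le6w_{j-1}(x,t_x)+3s_j.$$

Let $k\ge1$ be the number of lowest nodes under $x$ with an unignored level-$j$ demand. These demands came no earlier than $t_x$. Their witness sets are disjoint and contain no token counted in $w_{j-1}(x,t_x)$. So $w_j(x,t)\ge w_{j-1}(x,t_x)+ks_j$.

There are at most $2k$ nonfull level-$j$ blocks under $x$. The smaller nonfull blocks at proper ancestors of $x$ have total length at most $s_j$. Charging these to $x$, its total charge is at most
$$6w_{j-1}(x,t_x)+(2k+4)s_j\le6w_j(x,t).$$
Sum over $x$, and apply the induction hypothesis to the maximal subtrees incomparable with all these nodes. ∎

### 4.3 Filling arrays

Put $H=4\log N+1$, $\Gamma=32H^2$ and $\beta=1/(5H^2\Gamma)$.

Suppose we are given a finite collection of *slots* located at nodes, with $\nu(x)$ slots under $x$. Some nodes with $\nu(x)>0$ are *marked*. Their weight is $\nu(x)$, and their total weight is $W$.

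*Grains* then arrive at nodes in at most $2^{H-1}$ rounds. A marked node $x$ is *good* if the total number of grains under it lies in $[\nu(x)/\Gamma,\Gamma\nu(x)]$ and no round brings more than $\beta\nu(x)$ of them.

An *array* is a copy of the slots under a marked node, listed in depth-first order. The slots under any one node are consecutive in it.

**Lemma 9.** For $0<\varepsilon<1$ there are $L=(H/\varepsilon)^{O(1)}$ and an online rule with these properties.

1. It begins by creating arrays, copying each slot at most $L$ times.
2. Each arriving grain fills at most $L$ unfilled array slots.
3. At the end of a round it may permanently *close* an array whose unfilled fraction is at most $2^{-H}$. It then serves some marked nodes $x$ with their subarrays. Every filled slot in such a subarray was filled by a grain under $x$.
4. The good nodes that are not served have total weight at most $\varepsilon W$.

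*Proof.* Put $\gamma=\varepsilon/(6H)$ and $P=\lceil16H\Gamma/(\beta\gamma\varepsilon)\rceil$. The *depth* of a marked node will mean the number of marked nodes above it.

Starting at 1, divide the depths into bands $[d,d+\ell)$ with $\ell=\max(1,\lfloor d/P\rfloor)$. There are $O(P\log n)$ bands. Each marked $z$ at the first depth of a band gets one array. Its *team* consists of the marked nodes under it in that band.

The total weight at a depth is nonincreasing in the depth, and successive band lengths at most double. Therefore
$$\sum_z\ell\,\nu(z)\le3W.\tag{4}$$

Let $\mu_I(x)$ count the grains under $x$ in a dyadic interval $I$ of rounds, and put $\rho_I(x)=\mu_I(x)/\nu(x)$. A member $x$ of the team of $z$ *deviates* if, for some $I$, either

- $\rho_I(z)\ge\beta$ and $\rho_I(x)\le\beta/2$, or
- $\rho_I(z)<\beta$ and $\rho_I(x)\ge2\beta$.

Let $\xi$ be the fraction of the slots under $z$ that lie under deviating members.

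*The rule.* The team works in $H$ stages. A stage ends with the first round after which it contains a dyadic $I$ with $\rho_I(z)\ge\beta$.

Let $w(x)$ be the total weight of the members under $x$. At the start of a stage, let $U(x)$ count the unfilled slots under $x$. If $U(z)>0$, put $\tau=\gamma\ell\nu(z)/U(z)$. Assign each unfilled slot to the lowest member $x$ above it with $w(x)\ge\tau U(x)$, or to $z$ if there is none.

A grain fills as many slots assigned above it as possible, up to $\lceil2/\beta\rceil$, taking the lowest assignees first. After $H$ stages, close the array if allowed, and serve every member that satisfies property 3.

*The loss of one team.* A member is *spoiled* if a slot under it is assigned to a proper ancestor. Such a member has $w(x)<\tau U(x)$. Summing over the highest ones, each stage spoils weight at most $\gamma\ell\nu(z)$.

If a slot assigned to $x$ survives a completed stage, then $x$ received fewer than $\beta\nu(x)/2$ grains in that stage. So $x\ne z$ and $x$ deviates. Summing $U(x)\le w(x)/\tau$ over the highest such $x$ shows that at most $\xi U(z)/\gamma$ slots survive. If $\xi\le\gamma/2$ and all stages finish, the array is therefore closed and all unspoiled members are served.

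A stage without its last round is a union of at most $2H$ dyadic intervals with $\rho_I(z)<\beta$. A good nondeviating member thus receives fewer than $5H\beta\nu(x)$ grains per stage. If fewer than $H$ stages finish, it follows that every good member deviates.

In all cases, the unserved good weight in the team is at most
$$(H\gamma+2\xi/\gamma)\,\ell\nu(z).\tag{5}$$

*Summing the losses.* If $\ell=1$, then $\xi=0$. For the other teams define
$$\varphi(x)=\sum_I\min(\mu_I(x),\beta\nu(x)),\qquad \Phi(x)=\min(\varphi(x),2H\Gamma\nu(x)).$$
Each summand of $\varphi$, and also $\Phi$, is superadditive: its value at $x$ is at least its sum over any antichain under $x$.

Let $e(z)$ be $\Phi(z)$ minus the sum of $\Phi$ over the marked nodes under $z$ of depth $d+\ell$. Since $\ell\le d/P$, summation by parts gives
$$\sum_{z:\,\ell>1}\ell\,e(z)\le\frac1P\sum_{x\text{ marked}}\Phi(x)\le\frac{2H\Gamma W}{P}.\tag{6}$$

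Suppose first that $\Phi(z)=\varphi(z)$. Fix $I$ and consider the highest members deviating on $I$. If $\rho_I(z)\ge\beta$, each such $x$ has $I$-summand at least $\beta\nu(x)/2$ below $\beta\nu(x)$. If $\rho_I(z)<\beta$, its summand is at least $\beta\nu(x)$ below $\mu_I(x)$. Superadditivity and summation over $I$ give $e(z)\ge\beta\xi\nu(z)/2$.

Otherwise $\Phi(z)=2H\Gamma\nu(z)$, whereas good members have $\Phi(x)\le H\Gamma\nu(x)$. Then at most $e(z)/(H\Gamma)$ slots lie under good members, so the entire good weight is at most $\ell e(z)$.

By (4)–(6), the total loss is at most
$$3H\gamma W+\frac4{\beta\gamma}\cdot\frac{2H\Gamma W}P\le\varepsilon W.\qquad∎$$

### 4.4 Bob's strategy

Let $G$ and $Q$ be the least powers of two with $G\ge H$ and $Q\ge5120H^6$. Put
$$k=\left\lceil\sqrt{\log n/\log\log n}\right\rceil,\quad B=\lceil(2n)^{1/k}\rceil,\quad\delta_m=\frac{Q^{m-k}}{8G}\quad(0\le m\le k),$$
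$$\theta=\frac{\delta_0}{4H},\qquad\varepsilon=\frac{\delta_0}{32kH^3},\qquad K=GHL,\qquad a=20K,$$
where $L$ comes from Lemma 9. The numbers $B$, $a$ and $1/\delta_0$ are all $2^{O(\sqrt{\log n\log\log n})}$, and in particular $n^{o(1)}$.

**Events.** A node is *$i$-light* while its count is less than $N^i$. An *$i$-container* is a highest $i$-light node. The *$i$-event* of a token is its first move into an $i$-light node, which is necessarily a current $i$-container.

A node hosts at most $N^i$ such events. If $i<i'$, a token's $i'$-event happens no later than its $i$-event. Counting parents that are not light shows that at most
$$1+2n\,\#y/N^i\tag{7}$$
nodes under $y$ have ever been $i$-containers. Let $f(y,j)$ be the number of $(j-1)$-events so far under $y$.

**Clocks.** Clock $c$ is run by the $(c+2)$-containers. A container sends a *tick* to its whole subtree after every $N^{c-1}$ moves into nodes of that subtree. It also ticks when it ceases to be a container.

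The ticks received by a node divide time into rounds, numbered from zero. Comparable $(c+2)$-light nodes have received the same ticks, and fewer than $N^4=2^{H-1}$ of them.

Let $c_m(j)$ be the least multiple of $B^m$ that is at least $j$. Then $c_0(j)=j$, and clock $c_k(j)$ never ticks.

**Modules.** For $0\le m<k$, a *module* of order $m$ is a nonempty set $J=(iB^m,(i+1)B^m]\cap[1,\Lambda]$. It uses the clocks $c=c_m(j)$ and $c'=c_{m+1}(j)$, which do not depend on $j\in J$. Modules with the same $m$ and the same $i\bmod 2B$ form a *chain*. There are at most $2Bk$ chains.

If $J^-$ immediately precedes $J$ in its chain, put $b=c'(J^-)+2$. Then $b\le\min J-2$. At each node, group the $b$-events in order into *bundles* of $N^{b-1}$ tokens. The *volume* of a set of bundles is its number of tokens. The first module of a chain has no $b$-events and no bundles.

By (7), the incomplete bundles under $y$ contain at most
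$$N^{b-1}+2n\,\#y/N\tag{8}$$
tokens.

Call a pair $(y,j)$ *$g$-pending* if it is still unserved when $f(y,j)$ reaches $g\delta_kN^j$. Bob serves pairs by four rules.

**Rule A.** When $(y,j)$ becomes due, demand it if at least half of its tokens have not had their $(j-1)$-event. These tokens are the witnesses. Use one instance of Lemma 8.

A witness has already had its $j$-event, so it cannot later witness a greater level.

**Rule B.** Use one instance of Lemma 8 for each chain and each $0\le h<H$. Suppose $j\in J$, $\#y\le N^j$, and clock $c$ ends a dyadic interval of $2^h$ rounds at $y$. Consider the tokens that had their $(j-1)$-event under $y$ in this interval and have not had their $b$-event. If there are at least $\theta N^j$, demand $(y,j)$ with these witnesses. Make simultaneous demands in decreasing order of level.

A witness for level $j$ has already had the $b$-event of every higher module in the chain. Within its own module, its event for a greater level came no later than its event for $j$. The two nodes concerned share their ticks, so the demand at the greater level also came no later. Thus Lemma 8 applies.

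**Rule C.** Do the following for each module with bundles, each $0\le h<H$, and each *generation* $1\le g\le G$.

Suppose clock $c$ ends a dyadic interval $I$ of $2^h$ rounds that is the left half of a dyadic interval $I\cup I'$. Consider the bundles completed during $I$ since the last tick of clock $c'$. Mark a node $y$ receiving the present tick if, for some $j\in J$:

- $(y,j)$ is $g$-pending and still unserved;
- these bundles have volume at least $\delta_{m+1}N^j/(16H^2)$ under $y$.

This volume determines $j$, because it exceeds $N^{j-1}$ and is at most $N^j$.

Each highest marked node $z$ starts an *attempt*, which is an instance of Lemma 9. Its slots are these bundles under $z$. Its grains are the bundles completed under $z$ during $I'$. Each array slot is represented by an interval of length $N^{b-1}$, as described in §4.5.

The attempt stops at the end of $I'$ or at the next tick of clock $c'$. It is *aborted* earlier if $\#z$ reaches $N^{c+1}$.

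**Rule D.** Serve each $(G+1)$-pending pair immediately with a fresh interval of length $N^j$.

Within a move, Bob first processes bundles, higher modules first. Next he processes the ends of rounds in Rules B and C, then the stopping of attempts by clock $c'$, then Rule A. Last he determines the pending pairs and applies Rule D.

Every pair is served in time. If Rule A does not apply when $(y,j)$ becomes due, then
$$f(y,j)\ge N^j/2-nN^{j-1}\ge(G+1)\delta_kN^j,$$
so Rule D has applied if nothing else has. In particular, an unserved pair has $\#y\le N^j$.

Rules A and B use space $O(BkHS)$. It remains to bound the space used by Rules C and D.

### 4.5 Space for Rule C

For each completed bundle, its module hands out $a$ *cells*. A cell is an interval of length $N^{b-1}$, owned by the bundle's node and available to the preceding module. Filling an array slot means handing out that slot as one of these cells.

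For each $(g,h)$, a bundle is a slot in at most one attempt and a grain in at most one. So it creates at most $K$ array slots and fills at most $K$. The last module of a chain can therefore take all its arrays and cells from a private region of length $(a+K)S$.

Every other module uses the cells of the next module as *pages*. Their length is $p=N^{c'+1}$. A node receives $a$ pages for every $p$ of its $(c'+2)$-events.

Each $(c'+2)$-container $w$ keeps a store of pages. It starts with $3an$ pages from a separate reserve. Since $N^{c'+2}\le S$, bound (7) shows that all reserves together have length at most $k\Lambda\cdot9an^2S/N\le aS$.

Every token in a bundle completed under $w$ had its $(c'+2)$-event at some node $v$ above $w$. For every $p$ such tokens from $v$, the store takes $a$ of the pages of $v$. These pages are available, because each token is counted only once.

Let $X\le Np$ be the bundle volume completed under $w$ during its lifetime so far. Its store has received length at least
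$$aX-a(n+1)p+3anp\ge aX+anp.\tag{9}$$

Arrays are cut from unused space in the store, from left to right. If an array does not fit in the current page, abandon the rest of that page. At each tick of clock $c'$, the unfilled slots of unclosed arrays become *holes*. Cells not placed in arrays are taken from holes when possible, and otherwise from unused space.

The cells handed out have total length $aX$. We bound the rest of the space consumed. By (8), the bundle volume $Y$ completed between two ticks of clock $c'$ is at most $3np$.

- Arrays created since the last tick have length at most $KY\le3nKp$.
- Between two ticks, cells of length at least $KY$ are offered to holes, and new holes have length at most $KY$. By induction, holes never total more than $3nKp$.
- Unfilled slots in closed arrays have length at most $KX/N\le Kp$.
- An array has length at most $N^c\le p/N$, and the store has at most $2aN$ pages. So abandoned page ends have length at most $2ap$.

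The sum is at most $anp$. By (9), the store never runs out.

We also check disjointness. Within one module, intersecting served intervals lie in the same array and belong to comparable nodes. Suppose an interval served to $y$ meets an interval served to $x$ by a higher module. Following pages upward, the first interval lies in a cell of that higher module owned above $y$. This cell is in the subarray of $x$, so its owner is under $x$ by Lemma 9. Thus $y$ is under $x$.

Rule C is therefore legal and uses space $O(BkaS)$.

### 4.6 Space for Rule D

Let $W_g$ be the sum of $N^j$ over all $g$-pending pairs. Then $W_1\le8G(n+1)\Lambda S$. We prove
$$W_{g+1}\le W_g/2+S.\tag{10}$$

Fix a $(g+1)$-pending pair $(y,j)$. We first find an attempt in which it is marked and, unless the attempt is aborted, good.

Let $E_k$ be the time interval in which $f(y,j)$ grows from $g\delta_kN^j$ to $(g+1)\delta_kN^j$. It lies in one round of clock $c_k(j)$. Given $E_{m+1}$, look for a subinterval $E_m$ that lies in one round of clock $c_m(j)$ and has increment $\delta_mN^j$.

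This must fail for some $m\ge0$, since a round of clock $j$ has increment at most $N^{j-1}<\delta_0N^j$. At the first failure put $E=E_{m+1}$ and $\Delta=\delta_{m+1}N^j$. Take the order-$m$ module containing $j$. Then $E$ lies in one round of its clock $c'$, while each round of its clock $c$ contributes less than $\Delta/Q$ to $E$.

The complete rounds in $E$ contribute at least $\Delta/2$. They form at most $2H$ dyadic intervals, one of which contributes at least $\Delta/(4H)$. Descend from this interval through heavier halves to a single round. The discarded halves contribute at least $\Delta/(8H)$ in total. So there are sibling dyadic intervals $I,I'\subseteq E$, each contributing at least $\Delta/(8H^2)$.

The pair was not served by Rule B. At any tick of clock $c$, the past is a union of at most $H$ dyadic intervals. Hence, at these ticks, fewer than $H\theta N^j$ tokens counted by $f(y,j)$ have not had their $b$-event. Also, at most $nN^{j-1}$ tokens under $y$ had their $(j-1)$-event at a proper ancestor.

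Together with (8), this shows that the completed bundle volume under $y$ differs from $f(y,j)$ by at most $\delta_0N^j/2$ at every tick up to the end of $E$. Consequently:

- the bundle volumes under $y$ in $I$ and in $I'$ both lie in $[\Delta/(16H^2),2\Delta]$;
- each round of $I'$ has bundle volume at most $2\Delta/Q$ under $y$.

In particular the module has bundles, and $y$ is marked in a generation-$g$ attempt at the end of $I$. Unless aborted, this attempt runs through $I'$. Since $\Gamma/Q\le\beta$, the node $y$ is then good in it, and it is not served.

Measure weights in attempts by volume. Each $(g+1)$-pending pair thus contributes at least $\delta_0N^j/(16H^2)$, either as an unserved good node or as a marked node of an aborted attempt.

For fixed $(y,j)$, $m$ and $h$, the intervals $I$ are disjoint. So the total marked volume in generation $g$ is at most $kHW_g$. By Lemma 9, the unserved good volume is at most $\varepsilon kHW_g$.

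If an attempt is aborted, the pair $(z,j)$ that started it ends with $\#z\ge N^{j+1}$. The sum of $N^j$ over such pairs is at most $(n+1)\Lambda S/N$. Aborted attempts therefore have total marked volume at most $(n+1)^2kH\Lambda S/N$. We obtain
$$\frac{\delta_0}{16H^2}W_{g+1}\le\varepsilon kHW_g+\frac{(n+1)^2kH\Lambda S}{N},$$
which gives (10). Hence Rule D uses space $W_{G+1}\le3S$.

The four rules use total space $O(BkaS)$. Every served interval of level $j$ has length at least $\delta_0N^j/(16H^2)$. This proves Proposition 7 and Theorem 1. ∎

## References

1. J. L. Bentley and J. B. Saxe, Decomposable searching problems I: Static-to-dynamic transformation, *J. Algorithms* 1 (1980), 301–358.
2. A. R. Day, Increasing the gap between descriptional complexity and algorithmic probability, *Trans. Amer. Math. Soc.* 363 (2011), 5577–5604.
3. A. Drucker, High-confidence predictions under adversarial uncertainty, *ACM Trans. Comput. Theory* 5 (2013).
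4. P. Gács, On the relation between descriptional complexity and algorithmic probability, *Theoret. Comput. Sci.* 22 (1983), 71–93.
5. L. A. Levin, On the notion of a random sequence, *Soviet Math. Dokl.* 14 (1973), 1413–1416.
6. N. Littlestone, Learning quickly when irrelevant attributes abound: A new linear-threshold algorithm, *Machine Learning* 2 (1988), 285–318.
7. L. K. Schubert, *Predictability and Randomness*, Technical Report TR77-2, University of Alberta, 1977; arXiv, January 2024.
8. A. Shen, V. A. Uspensky and N. Vereshchagin, *Kolmogorov Complexity and Algorithmic Randomness*, Mathematical Surveys and Monographs 220, American Mathematical Society, 2017.
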